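\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\hz}{\mathring h}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\En}{\mathsf E}
\newcommand{\Mn}{\mathsf M}
\newcommand{\Cl}{\mathsf C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{The dimension of harmonic measure in Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

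\begin{document}
\maketitle

\begin{abstract}
We prove a version of Makarov's theorem in $\gamma$-Liouville quantum gravity (LQG) for every $\gamma\in(0,2)$. Harmonic measure on any connected local set of the underlying Gaussian free field has dimension $2d_\gamma/(4+\gamma^2)$ in the LQG metric, where $d_\gamma$ is the dimension of the whole space. In contrast to the KPZ formula, the set need not be independent of the field. The result holds almost surely for all LQG metric balls at once, and gives the value $6/5$ for the Brownian plane. We also prove a discrete counterpart: for simple random walk on the Poisson--Voronoi tessellation of the Brownian plane, the hitting distribution of a ball of radius $R$ is concentrated on $R^{6/5+o(1)}$ cells.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Makarov's theorem~\cite{Mak} says that harmonic measure on a simply connected planar domain has dimension one, however rough the boundary is. For domains bounded by the Schramm--Loewner evolution (SLE), much finer information is available. The multifractal spectrum of harmonic measure was predicted by Duplantier~\cite{Dup} and established in~\cite{GMSun}. Gwynne, Holden and Miller~\cite{GHM} found the dimension of the image of a deterministic set under a conformal map into the complement of an SLE curve. Their proof passes through Liouville quantum gravity (LQG): the set and its image are each related to one quantum dimension by a KPZ formula.

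LQG with parameter $\gamma\in(0,2)$ is the random geometry obtained by exponentiating a Gaussian free field (GFF) $h$. It comes with an area measure $\mu_h$~\cite{DS} and a metric $D_h$~\cite{DDDF,GM}. For $\gamma=\sqrt{8/3}$ it is equivalent to the Brownian map and its relatives~\cite{MS}. The KPZ formula converts Euclidean dimensions into quantum ones, and its rigorous versions~\cite{DS,RV,GHMkpz,GP} concern sets which are \emph{independent} of $h$. This hypothesis matters. The formula fails for level lines and flow lines of $h$~\cite{Aru}, and for arbitrary sets one only has worst-case inequalities~\cite{GP}.

The sets which belong to the geometry itself, starting with its metric balls, are not independent of $h$. The dimension of the full boundary of an LQG ball was computed in~\cite{Gwy,GPS}. Brownian motion started outside the ball sees only its outer boundary, which is much less well understood. One would like to know how large a part of the boundary it actually hits. For large critical random trees, Curien and Le Gall~\cite{CLGtree} showed that harmonic measure on a ball of radius $n$ is carried by about $n^{\beta}$ vertices, where $\beta\approx0.78$.

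In this paper we answer this question for LQG, for every $\gamma$. The answer does not depend on how the set was grown. It is the same for every connected \emph{local set} of the field, that is, for everything that a Markovian exploration can produce (Theorem~\ref{thm-local}). It holds for all metric balls simultaneously (Theorem~\ref{thm-balls}). It also holds, down to the scale of single vertices, for simple random walk on a random planar graph approximating the Brownian plane (Theorem~\ref{thm-walk}). The last result is a quantum gravity analogue of Lawler's discrete Makarov theorem on $\mathbb Z^2$~\cite{Law}.

Makarov's proof rests on the fact that $\log|F'|$, for $F$ conformal, is a harmonic function with bounded oscillation on Whitney squares. We apply the same martingale idea to the conditional mean of the field outside a local set. This function is harmonic too, but its oscillations are unbounded and are correlated with the set. We show that they are nevertheless bounded on average along \emph{every} chain of Whitney squares. It follows that harmonic measure ignores the thick and thin points of the field.

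For the random walk, we use only a qualitative invariance principle~\cite{GMSvor}, with no rate of convergence. We show that it holds at most scales around every point, and then add up the information gained from one scale to the next, in the manner of the local entropy averages of Hochman and Shmerkin~\cite{HS}.

\subsection{Main results}

For $\gamma\in(0,2)$, let $d_\gamma$ be the Hausdorff dimension of the $\gamma$-LQG metric and put
\begin{equation}
Q=\frac2\gamma+\frac\gamma2,\qquad \xi=\frac{\gamma}{d_\gamma},\qquad\text{so that}\qquad \frac1{\xi Q}=\frac{2d_\gamma}{4+\gamma^2}.
\end{equation}
We write $\dim$ and $\dim_h$ for Hausdorff dimension in the Euclidean metric and in $D_h$, and $B(x,r)$ and $\cB(x,s)$ for the corresponding open balls. The average of $h$ on $\partial B(x,r)$ is $h_r(x)$.

Our fields have the following form on the unit disk $\D$:
\begin{equation}\label{eqn-field}
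h=\hz+g-\alpha\log|\cdot| .
\end{equation}
Here $\hz$ is a zero-boundary GFF, $g$ is an independent continuous function, and $\alpha\in[0,Q)$. This includes the whole-plane GFF with $h_1(0)=0$ and the $\gamma$-quantum cone in its circle average embedding~\cite{DMS}. A \emph{local continuum} is a local set of $\hz$ (see Section~\ref{sec-background}) which is a compact connected subset of $\D$ with more than one point.

\begin{thm}\label{thm-local}
Let $\gamma\in(0,2)$, let $h$ be as in~\eqref{eqn-field}, and let $K$ be a local continuum. Almost surely, the following holds for each component $U$ of $(\C\cup\{\infty\})\setminus K$, with $\omega$ the harmonic measure of $U$ from any of its points.
\begin{enumerate}[(i)]
\item For $\omega$-a.e.\ $x$ and every $\ep>0$, we have $h_r(x)=O((\log r^{-1})^{1/2+\ep})$ as $r\to0$.
\item For $\omega$-a.e.\ $x$,
\begin{equation}\label{eqn-main}
\lim_{s\to0}\frac{\log\omega(\cB(x,s))}{\log s}=\frac1{\xi Q}.
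\end{equation}
\item If $f:\D\to U$ is conformal, there is a set $Y_0\subset\partial\D$ of full Lebesgue measure, on which $f$ has radial limits, such that
\begin{equation}\label{eqn-transform}
\dim_h f(Y)=\frac{\dim Y}{\xi Q}\qquad\text{for every }Y\subset Y_0 .
\end{equation}
\end{enumerate}
\end{thm}

By~\eqref{eqn-main}, $\omega$ is carried by a set of $D_h$-dimension $1/(\xi Q)$ and gives no mass to any set of smaller dimension. The theorem applies, for example, to segments of level lines and flow lines of $h$.

\begin{remark}
The transformation formula of~\cite{GHM} is built from the KPZ parabola $\Psi_\gamma(d)=(1+\gamma^2/4)d-\gamma^2d^2/4$. The constant above is $d_\gamma/(2\Psi_\gamma'(0))$, so only the tangent to the parabola at the origin survives. The formula of~\cite{GHM} holds for each fixed set but not for all sets at once. Formula~\eqref{eqn-transform} holds for all subsets of one set of full measure.
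\end{remark}

A metric ball with fixed centre and radius is a local set. Our second theorem says that there are no exceptional centres or radii.

\begin{thm}\label{thm-balls}
Let $\gamma\in(0,2)$ and let $h$ be a whole-plane GFF or a $\gamma$-quantum cone. Almost surely, conclusions (i)--(iii) of Theorem~\ref{thm-local} hold for $K=\overline{\cB(z,s)}$, simultaneously for all $z\in\C$ and $s>0$. In particular, harmonic measure on every ball of the Brownian plane has dimension $6/5$.
\end{thm}

\begin{remark}
For $\gamma=\sqrt{8/3}$ the complement of a fixed filled ball has an exact description as a quantum surface~\cite{MS}. In that case the value $6/5$ can also be extracted from the one-dimensional KPZ theory~\cite{RV}. We know of no such description for other $\gamma$, and we do not use one.

Locality cannot be dropped from Theorem~\ref{thm-local}. A geodesic of the Brownian plane has dimension $1$, so it cannot carry a measure of dimension $6/5$. Put differently, in the Brownian plane no local continuum has dimension less than $6/5$.
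\end{remark}

To state the discrete result, let $(\mathcal X,D,\mu,o)$ be the Brownian plane~\cite{CLGplane} and let $\cP$ be a Poisson process of intensity $\mu$. The Voronoi cell of $p\in\cP$ consists of the points which are at least as close to $p$ as to any other point of $\cP$. Two cells are adjacent if they intersect. For $R>0$, let $\Cl_R$ be either
\begin{itemize}
\item the set of cells which meet the closed $D$-ball of radius $R$ about $o$, or
\item the smallest graph-distance ball about the cell of $o$ whose union is not contained in that $D$-ball.
\end{itemize}

\begin{thm}\label{thm-walk}
For each $\ep>0$, the following holds with probability tending to $1$ as $R\to\infty$. Start a simple random walk from any cell whose centre is at distance at least $2R$ from $o$. Let $H$ be the law of the first cell of $\Cl_R$ which it visits, given that it visits one. Then
\begin{equation}
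H\bigl(\{v\in\Cl_R:\ R^{-6/5-\ep}\le H(v)\le R^{-6/5+\ep}\}\bigr)\ge1-\ep .
\end{equation}
\end{thm}

Thus $R^{6/5+\ep}$ cells suffice to carry almost all of the hitting distribution, while any $R^{6/5-2\ep}$ cells carry almost none of it.

\subsection{GFF/LQG background}\label{sec-background}

We normalize the GFF so that circle averages have variance $\log r^{-1}+O(1)$, and we extend zero-boundary fields by zero.

A random compact set $K\subset\D$ is \emph{local}~\cite{SS} if there is a $\sigma$-algebra $\mathcal F\supset\sigma(K,g)$ such that
\begin{equation}\label{eqn-markov}
\hz=h^0+\fh\qquad\text{on }\D\setminus K,
\end{equation}
where $\fh$ is harmonic and $\mathcal F$-measurable, and $h^0$ is a zero-boundary GFF on $\D\setminus K$ given $\mathcal F$. By~\cite[Lemma 3.9]{SS}, it suffices that $\PP[K\subset V\mid\hz,g]$ depend only on $(\hz|_V,g)$ for each open set $V$.

We use the following properties of the LQG metric~\cite{GM,DFGPS}. It is a length metric, and the $D_h$-length of a path is determined by the field near the path. Adding a constant $b$ to $h$ multiplies $D_h$ by $e^{\xi b}$ and $\mu_h$ by $e^{\gamma b}$. The map $w\mapsto rw+z$ carries the metric and measure of $h(r\cdot+z)+Q\log r$ to those of $h$. For the fields of Theorem~\ref{thm-balls}, $D_h$ is geodesic, and the identity map between $D_h$ and the Euclidean metric is locally H\"older continuous in both directions.

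The concentration estimate~\cite[Proposition 3.1]{DFGPS} and a union bound give the following.
\begin{enumerate}
\item[(D)] Fix $\ep>0$ and a compact subset of $\D\setminus\{0\}$. Almost surely, for all $z$ in this set and all small dyadic $r$, each path across the annulus $B(z,2r)\setminus B(z,r)$ has $D_h$-length at least $r^{\xi Q+\ep}e^{\xi h_r(z)}$. Moreover, there are a loop around this annulus and a path from $\partial B(z,r/2)$ to $\partial B(z,2r)$, each of $D_h$-length at most $r^{\xi Q-\ep}e^{\xi h_r(z)}$.
\end{enumerate}

Call a radius $t$ \emph{$M$-good} at $z$ if the harmonic extension of the field from outside $B(z,t)$ differs from its value at $z$ by at most $M$ on $B(z,15t/16)$. We use~\cite[Proposition 4.3]{MQ}.
\begin{enumerate}
\item[(S)] For the whole-plane GFF and any $b,\beta>0$, there are $M$ and $C$ with the following property. For all $z$ and $n$, the probability that more than $\beta n$ of the radii $2^{-1},\dots,2^{-n}$ fail to be $M$-good at $z$ is at most $Ce^{-bn}$.
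\end{enumerate}

Now let $\gamma=\sqrt{8/3}$, so that $d_\gamma=4$ and $\gamma Q=10/3$. The $\gamma$-quantum cone $(\C,D_h,\mu_h,0)$ is the Brownian plane, up to normalizing constants~\cite{MS,GM}. Its law is unchanged when distances are multiplied by $t$ and areas by $t^4$.

Let $\cP^\lambda$ be a Poisson process of intensity $\lambda\mu_h$. We identify each Voronoi cell with its centre in $\C$. A cell contains every geodesic from its centre to one of its points. We say that the walk from $p\in\cP^\lambda$ \emph{$(\delta,r)$-shadows} Brownian motion in an open set $O$ if the following holds, given $(h,\cP^\lambda)$. The linearly interpolated walk can be coupled with a Brownian motion from $p$ so that, with probability at least $1-\delta$, an initial segment of the walk is within uniform distance $\delta r$ of the Brownian motion stopped on leaving $O$, after a time change.

For each bounded open set $O$ and each $\delta>0$, the following hold with probability tending to $1$ as $\lambda\to\infty$.
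\begin{enumerate}
\item[(V1)] Every point of $O$ is within $D_h$-distance $\lambda^{-1/4+\delta}$ of $\cP^\lambda$.
\item[(V2)] The walk from every $p\in\cP^\lambda\cap O$ $(\delta,1)$-shadows Brownian motion in $O$.
\end{enumerate}
Statement (V1) holds because the Brownian plane has a measure-preserving parameterization by $\mathbb R$ which is locally H\"older of every order less than $1/4$~\cite{CLGplane}. Statement (V2) is the quenched invariance principle of Gwynne, Miller and Sheffield~\cite[Theorem 1.1 and Section 3]{GMSvor}.

\section{Proofs}

Dyadic squares are half-open. A dyadic square $S$ has side $\ell(S)$ and centre $c(S)$, and has \emph{level} $i$ if $\ell(S)=2^{-i}$. The square of level $i$ containing $x$ is $S_i(x)$.

Two squares are \emph{neighbours} if their closures meet and their levels differ by at most one. This defines a graph of bounded degree, to which the words ``path'' and ``connected'' refer when applied to squares. If the levels of two squares differ by at most $t$, and their distance is at most $2^t$ times the larger side, then they are joined by a path of $O(t+1)$ steps.

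We fix $\theta\in(0,1/20)$ and $c_0>0$. Constants $c,C$ may depend on these two numbers. The integer $k$ is assumed to be large in terms of them, and we put
\[
m_k=\lceil k^{1+\theta}\rceil .
\]

\subsection{Harmonic functions along a Brownian path}

This subsection contains the estimates which do not involve the field. Let $U$ be a simply connected proper subdomain of $\C$, or let $U=\D\setminus K$ for a continuum $K$ of diameter at least $c_0$. Write $\delta_U(z)=\dist(z,\C\setminus U)$.

The \emph{Whitney squares} of $U$ are the maximal dyadic squares $W$ with $\dist(W,\C\setminus U)\ge10\ell(W)$. They partition $U$, and $10\ell(W)\le\delta_U\le24\ell(W)$ on $W$. Two Whitney squares which touch are neighbours.

Under $\PP_y$, let $B$ be a Brownian motion from $y\in U$, stopped at its exit time $\tau$ from $U$. Let $W(y)$ be the Whitney square containing $y$, and let $i_1$ be its level. For $i>i_1$, let $\tau_i$ be the first time that $B$ reaches the closure of a Whitney square of level $i$, and let $W_i$ be that square. For $i\le i_1$, put $\tau_i=0$ and $W_i=W(y)$.

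\begin{lem}\label{lem-bm}
\begin{enumerate}[(i)]
\item For all $i$ and all $t\ge1$, we have $\PP_y[|B_\tau-c(W_i)|>t2^{-i}]\le Ct^{-1/2}$.
\item The expected number of Whitney squares of any one level visited by $B$ is at most $C$.
\item Let $\varphi$ be harmonic in $U$ and put $e(W)=\ell(W)^2\sup_W|\nabla\varphi|^2$. Suppose that $\sum_{W\in\cA}e(W)\le M$ for every connected set $\cA\ni W(y)$ of at most $m$ Whitney squares. Then, outside an event of probability at most $Ck/m+CM/T^2$, up to time $\tau_{i_1+k}$ the path visits at most $m$ Whitney squares and satisfies $|\varphi(B_t)-\varphi(y)|\le T$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) is the Beurling estimate, applied at time $\tau_i$.

From any point of a Whitney square of side $\ell$, the path has probability at least $c$ of leaving $U$ within time $\ell^2$ and before moving distance $100\ell$. This has two consequences. First, the expected time spent in a Whitney square $W$, from any starting point in $\overline W$, is at most $C\ell(W)^2$. Second, the expected number of Whitney squares of side $\ell$ which are visited is at most $C$ times the probability that one of them is visited. This proves (ii).

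For $\ell>2^{-i_1}$ the last probability is at most $C(2^{-i_1}/\ell)^{1/2}$, again by the Beurling estimate. Hence the expected number of squares visited up to time $\tau_{i_1+k}$ is at most $Ck$.

Let $\sigma$ be the minimum of $\tau_{i_1+k}$ and the first time at which more than $m$ squares have been visited. The squares visited before $\sigma$ form a connected set of size at most $m$. Therefore
\[
\E_y\int_0^\sigma|\nabla\varphi(B_t)|^2\,dt\le C\sum_We(W)\,\PP_y[W\text{ is visited before }\sigma]\le CM .
\]
Assertion (iii) now follows from the inequalities of Markov and Doob.
\end{proof}

We will need Makarov's theorem in a form which is uniform in the domain. We include the short proof, which follows Makarov's idea.

\begin{lem}\label{lem-makarov}
Let $U$ be simply connected, let $1/k\le\delta_U(y)\le10$, and let $\omega$ be harmonic measure from $y$.
\begin{enumerate}[(i)]
\item There are at most $2^{k+k^{2/3}}$ squares of level $k$ whose union has $\omega$-measure at least $1-Ck^{-\theta}$.
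\item Any union of at most $2^{k-k^{2/3}}$ squares of level $k$ has $\omega$-measure at most $Ck^{-\theta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F:U\to\D$ be conformal with $F(y)=0$, and let $\varphi=\log|F'|$. By the Koebe estimates, $e(W)\le C$ for all $W$ and $|\varphi(y)|\le C\log k$. Moreover, $F(W)$ contains, and is contained in, a hyperbolic disk of radius $\asymp1$ about $F(c(W))$. So the probability that $B$ visits $W$ is
\[
p(W)\asymp1-|F(c(W))|\asymp\ell(W)\,e^{\varphi(c(W))}.
\]
Apply Lemma~\ref{lem-bm} with $m=m_k$, $T=k^{0.6}$ and $t=k$. With probability at least $1-Ck^{-\theta}$,
\[
2^{-k-2k^{0.6}}\le p(W_k)\le2^{-k+2k^{0.6}}\qquad\text{and}\qquad|B_\tau-c(W_k)|\le k2^{-k}.
\]

By Lemma~\ref{lem-bm}(ii), at most $C2^{k+2k^{0.6}}$ Whitney squares of level $k$ satisfy the lower bound on $p$. The squares of level $k$ within distance $k2^{-k}$ of these give (i).

For (ii), at most $Ck^22^{k-k^{2/3}}$ Whitney squares of level $k$ lie within distance $k2^{-k}$ of the given union. The probability of visiting one of them which satisfies the upper bound on $p$ is at most $Ck^22^{2k^{0.6}-k^{2/3}}$.
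\end{proof}

Lemma~\ref{lem-makarov} implies that $\log\omega(B(x,2^{-k}))=-k\log2+O(k^{0.7})$ outside a set of $\omega$-measure $Ck^{-\theta}$. Apply the Borel--Cantelli lemma along $k=\lfloor n^{2/\theta}\rfloor$, after a M\"obius transformation if $\infty\in U$. This gives the familiar statement
\begin{equation}\label{eqn-makarov}
\lim_{r\to0}\frac{\log\omega(B(x,r))}{\log r}=1\qquad\text{for $\omega$-a.e.\ }x
\end{equation}
for every complementary component of a continuum.

\subsection{The field along chains of squares}

In this subsection $K$ is a local continuum, $U=\D\setminus K$, and $h^0,\fh$ are as in~\eqref{eqn-markov}. We show that the average of the field changes little along a Brownian path in $U$.

Fix a smooth radial probability density supported in $\D$. Let $a(S)$ be the integral of $\hz$ against this density, rescaled by $\ell(S)$ and centred at $c(S)$. By the Borell--TIS inequality and a union bound, almost surely for all large $i$,
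\begin{equation}\label{eqn-circle}
|\hz_r(x)-a(S_i(x))|\le C\sqrt i\qquad\text{for }r\in[2^{-i},2^{5-i}],
\end{equation}
uniformly for $x$ in any compact subset of $\D$.

For a square $S$ of side $\ell$ and a distribution $\phi$, let $[\phi]_S$ be the supremum of $|(\phi,\psi)|$ over smooth $\psi$ supported in $B(c(S),5\ell)$ with $|\nabla^j\psi|\le\ell^{-2-j}$ for $j=0,1,2$. Let $[\phi]^\circ_S$ be the same supremum restricted to $\int\psi=0$. Define the \emph{energy}
\[
\En(S)=([\hz]_S^\circ)^2+\mathbf 1_{\{S\text{ is a Whitney square of }U\}}\,[h^0]_S^2 .
\]
The mean value property of $\fh$ gives, for neighbours $S,S'$ and for Whitney squares $W$,
\begin{equation}\label{eqn-energy}
|a(S)-a(S')|^2\le C\En(S),\qquad
\ell(W)^2\sup_W|\nabla\fh|^2+\sup_W|\fh-a(W)|^2\le C\En(W).
\end{equation}

A single square can have large energy. The next lemma says that a long chain cannot have large average energy, however it is chosen. Call a family of squares \emph{sparse} if its members are pairwise disjoint, or if they have pairwise distinct levels.

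\begin{lem}\label{lem-chain}
For each $b\ge1$ there is $C_b$ such that the following holds for every $m\ge1$, outside an event of probability at most $e^{-bm}$. If $\diam K\ge c_0$, then
\[
\sum_{S\in\cS}\En(S)\le C_b\,m
\]
for every sparse family $\cS$ contained in a connected set of at most $m$ squares which includes $[0,1)^2$.
\end{lem}

\begin{proof}
There are at most $C^m$ such families, since the graph has bounded degree. It therefore suffices to fix $\cS$ and to prove
\begin{equation}\label{eqn-tail}
\PP\Bigl[\diam K\ge c_0,\ \sum_{S\in\cS}\En(S)>(C\sqrt m+t)^2\Bigr]\le2e^{-ct^2}\qquad(t>0).
\end{equation}
We treat the two terms of $\En$ separately, the second one conditionally on $\mathcal F$. In each case the square root of the sum is a seminorm of a Gaussian field. By the Borell--TIS inequality, we need only show that this seminorm has mean at most $C\sqrt m$, and that it is bounded by $C\|\nabla\phi\|_2$ on the Cameron--Martin space.

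Let $\phi\in H^1_0(\D)$. By the Poincar\'e inequality,
\[
[\phi]^\circ_S\le C\ell(S)\inf_S\mathcal M|\nabla\phi|,
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Since $\cS$ is sparse, there are pairwise disjoint sets $E_S\subset S$ with $|E_S|\ge|S|/2$: remove from $S$ the smaller members of $\cS$. Hence
\[
\sum_{S\in\cS}([\phi]_S^\circ)^2\le C\sum_{S\in\cS}\int_{E_S}(\mathcal M|\nabla\phi|)^2\le C\|\nabla\phi\|_2^2 .
\]

Now let $\phi\in H_0^1(U)$. As $W$ ranges over the Whitney squares, the balls $B(c(W),5\ell(W))$ have bounded overlap, and $\delta_U\asymp\ell(W)$ on them. Therefore
\[
\sum_W[\phi]_W^2\le C\int_U\frac{\phi^2}{\delta_U^2}\le C\|\nabla\phi\|_2^2 .
\]
The last step is Hardy's inequality~\cite{Anc}. It holds with a constant depending only on $c_0$, because $U\subset\D$ and each component of $\C\setminus U$ has diameter at least $c_0$.

Finally, the Poincar\'e and Hardy inequalities also show that the pairings in the definition of $\En(S)$ have variance at most $C\ell(S)^2\|\psi\|_2^2$. The embedding of $H^2_0$ into $L^2$ on a planar disk is Hilbert--Schmidt. So each term of $\En(S)$ has mean at most $C$, and~\eqref{eqn-tail} follows.
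\end{proof}

For a square $S_0$, put
\[
\Mn(S_0)=\max_{\cA}\Bigl(\sum_{W\in\cA\text{ Whitney}}\En(W)+\max_{S\in\cA}\En(S)\Bigr),
\]
where $\cA$ ranges over connected sets of at most $m_k$ squares containing $S_0$. We call $S_0$ \emph{tame} if $\Mn(S_0)\le k^{1+3\theta}$.

\begin{lem}\label{lem-thick}
Suppose that $\diam K\ge c_0$. Let $S_0$ be a tame square of level $i_0$ and side $\ell_0$. Let $y\in U$ satisfy
\[
|y-c(S_0)|\le10\ell_0\qquad\text{and}\qquad\ell_0/k\le\delta_U(y)\le24\ell_0 .
\]
With $\PP_y$-probability at least $1-Ck^{-\theta}$, every square $S$ of level $i\in[i_0,i_0+k]$ within distance $10\cdot2^{-i}$ of $B_\tau$ satisfies
\[
|a(S)-a(S_0)|\le k^{1/2+3\theta}.
\]
\end{lem}

\begin{proof}
A path of $O(\log k)$ squares joins $S_0$ to $W(y)$. By tameness and~\eqref{eqn-energy}, Lemma~\ref{lem-bm}(iii) applies to $\varphi=\fh$ with $m=\lfloor m_k/2\rfloor$, $M=Ck^{1+3\theta}$ and $T=k^{1/2+2\theta}$. We also apply Lemma~\ref{lem-bm}(i) with $t=k^4$ for each $i$. Thus, with probability at least $1-Ck^{-\theta}$:
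\begin{itemize}
\item at most $m_k/2$ Whitney squares are visited up to time $\tau_{i_0+k}$;
\item for all $i\in[i_0,i_0+k]$, we have $|\fh(B_{\tau_i})-\fh(y)|\le k^{1/2+2\theta}$ and $|B_\tau-c(W_i)|\le k^42^{-i}$.
\end{itemize}

On this event, a path of $O(\log k)$ squares joins $W_i$ to $S$. The two short paths and the visited squares form a connected set of size at most $m_k$ containing $S_0$. So each of these squares has energy at most $k^{1+3\theta}$. By~\eqref{eqn-energy},
\[
|a(S)-a(S_0)|\le|\fh(B_{\tau_i})-\fh(y)|+C(\log k)\,k^{1/2+3\theta/2}\le k^{1/2+3\theta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{thm-local} and~\ref{thm-balls}}

The error probability in Lemma~\ref{lem-chain} is small enough to handle many local sets at once. This gives the following statement, which contains both theorems.

\begin{prop}\label{prop-family}
For each $k\in\{2,4,8,\dots\}$, let $\mathcal N_k$ be a family of at most $e^{Lk}$ local continua, where $L$ is a constant. Almost surely, conclusions (i)--(iii) of Theorem~\ref{thm-local} hold for every continuum $K\subset\D$ which, for all large such $k$, is within Euclidean Hausdorff distance $4^{-k}$ of a member of $\mathcal N_k$.
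\end{prop}

\begin{proof}
\emph{Proof of (i).} Since $m_k/k\to\infty$, the Borel--Cantelli lemma shows that almost surely, for all large dyadic $k$, the conclusion of Lemma~\ref{lem-chain} with $m=2m_k$ and $b=1$ holds for every member of $\mathcal N_k$. We may assume this for a sequence of values of $c_0$ and $\theta$ tending to zero.

Take $K$ as in the statement, with $\diam K\ge2c_0$, and let $y\in\D\setminus K$. Let $K'\in\mathcal N_k$ be within Hausdorff distance $4^{-k}$ of $K$, and let $S_0$ be the Whitney square of $\D\setminus K'$ containing $y$. The level of $S_0$ stays bounded as $k\to\infty$. Hence $\Mn(S_0)\le Cm_k$, and $S_0$ is tame for large $k$.

Run a Brownian motion from $y$ until it comes within distance $4^{-k}$ of $K\cup\partial\D$. By the Beurling estimate, its exit points from $\D\setminus K$ and from $\D\setminus K'$ are then within $2^{-k}$ of each other, except with probability $C2^{-k/2}$. By Lemma~\ref{lem-thick}, the exit point $x$ from $\D\setminus K$ satisfies
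\[
\max_{0\le i\le k}|a(S_i(x))|\le2k^{1/2+3\theta}
\]
with probability at least $1-Ck^{-\theta}$.

These error probabilities are summable over dyadic $k$. With~\eqref{eqn-circle}, this proves (i) for Brownian motion killed on $\partial\D$. Here we use that $g$ is continuous and that harmonic measure does not charge the origin. Unkilled Brownian motion makes only finitely many excursions from $\partial\D$ to a small neighbourhood of $K$ before hitting $K$, so (i) follows.

\emph{Proof of (ii).} Let $\mathcal T$ be the set of $x\in\D\setminus\{0\}$ with $h_r(x)=o(\log r^{-1})$. Fix $\ep>0$. We can write $\mathcal T$ as a countable union of Borel sets $\mathcal T_p$, each relatively compact in $\D\setminus\{0\}$, on which $|h_r(x)|\le\ep\log r^{-1}$ for all $r\le1/p$. We claim that, for $|x-x'|$ small enough,
\begin{align}
D_h(x,x')&\ge|x-x'|^{\xi Q+C\ep}&&\text{if }x\in\mathcal T_p,\label{eqn-lower}\\
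D_h(x,x')&\le|x-x'|^{\xi Q-C\ep}&&\text{if }x,x'\in\mathcal T_p,\label{eqn-upper}
\end{align}
where $C$ depends only on $\gamma$.

The first bound is the crossing estimate in (D). For the second, take a dyadic $r$ with $|x-x'|<r\le2|x-x'|$. The loops and paths given by (D) around $x$, at all dyadic scales up to $4r$, form a connected set. It accumulates at $x$ and has total length at most $r^{\xi Q-C\ep}$. The same is true around $x'$. The second set crosses the loop at scale $r$ around $x$, because that loop surrounds $x'$. This proves~\eqref{eqn-upper}.

For $x\in\mathcal T_p$ and small $r$, we obtain
\[
\cB(x,r^{\xi Q+C\ep})\subset B(x,r),\qquad\mathcal T_p\cap B(x,r)\subset\cB(x,r^{\xi Q-C\ep}).
\]
By (i), $\omega$ is carried by $\mathcal T$. By the Besicovitch density theorem, $\omega(\mathcal T_p\cap B(x,r))\sim\omega(B(x,r))$ for $\omega$-a.e.\ $x\in\mathcal T_p$. Now~\eqref{eqn-main} follows from~\eqref{eqn-makarov} on letting $\ep\to0$.

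\emph{Proof of (iii).} By~\eqref{eqn-lower} and~\eqref{eqn-upper}, we have $\dim_hX=(\dim X)/(\xi Q)$ for every $X\subset\mathcal T$. Let $Y_0$ be the set of $\zeta\in\partial\D$ such that
\[
\log|f'((1-t)\zeta)|=o(\log t^{-1})\quad\text{as }t\to0,\qquad\text{and}\qquad f(\zeta)\in\mathcal T.
\]
It has full measure, by (i) and Makarov's law of the iterated logarithm~\cite{Mak}. It remains to check that $\dim f(Y)=\dim Y$ for $Y\subset Y_0$.

After a countable decomposition we may assume that $t^\ep\le|f'((1-t)\zeta)|\le t^{-\ep}$ for all $\zeta\in Y$ and all $t\le t_0$. Integrating along radii and using Koebe distortion shows that $f$ is $(1-\ep)$-H\"older on $Y$. Hence $\dim f(Y)\le(\dim Y)/(1-\ep)$.

Conversely, suppose that $\zeta\in Y$ and that $f(\zeta)$ lies in a given ball of small radius $t$. Then $f((1-t)\zeta)$ is within distance $Ct^{1-\ep}$ of this ball, and at distance at least $ct^{1+\ep}$ from $\partial U$. So it lies in one of at most $Ct^{-4\ep}$ Whitney squares. Each of these has bounded hyperbolic diameter, so the possible points $\zeta$ are covered by $Ct^{-4\ep}$ arcs of length $Ct$. Hence $\dim Y\le\dim f(Y)+4\ep$.
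\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-local}]
Take $\mathcal N_k=\{K\}$ in Proposition~\ref{prop-family}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-balls}]
Both fields are invariant in law under rescaling space and adding a suitable constant, and this operation maps balls to balls. So it suffices to treat balls contained in $B(0,1/4)$.

For deterministic $z$ and $s$, let $K_{z,s}$ be $\overline{\cB(z,s)}$ if this set is contained in $B(0,1/2)$, and $\overline{B(0,1/2)}$ otherwise. For open $V$, the event $\{K_{z,s}\subset V\}$ is determined by $h|_V$. Thus $K_{z,s}$ is a local continuum.

Let $\mathcal N_k$ consist of the sets $K_{z,s}$ with $z\in2^{-Lk}\mathbb Z^2\cap B(0,1/2)$ and $s\in2^{-Lk}\mathbb N\cap(0,k]$. In a geodesic space, the Hausdorff distance between two closed balls is at most the distance between their centres plus the difference of their radii. Take $L$ large in terms of the H\"older exponents between $D_h$ and the Euclidean metric. Then almost surely every ball in $B(0,1/4)$ is within Euclidean Hausdorff distance $4^{-k}$ of a member of $\mathcal N_k$ for all large $k$. Proposition~\ref{prop-family} applies.

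For $\gamma^2=8/3$ we have $d_\gamma=4$, and $2d_\gamma/(4+\gamma^2)=6/5$.
\end{proof}

\subsection{Random walk at a single scale}\label{sec-walk}

For the rest of the proofs, $\gamma=\sqrt{8/3}$, $h$ is the $\gamma$-quantum cone, and $\theta=1/100$. Fix a small $\ep>0$ and put
\[
\varrho=\lambda^{-1/4+\ep/40}.
\]
In this subsection we compare the walk with Brownian motion over $k$ consecutive dyadic scales, and show that the comparison is available at most scales around every point.

For a point $c$, a radius $r$ and a small $\delta>0$, consider the following conditions.
\begin{enumerate}
\item[(G1)] Every set of $D_h$-diameter at most $10\varrho$ which meets $B(c,8r)$ has Euclidean diameter at most $\delta r$.
\item[(G2)] The walk from each point of $\cP^\lambda$ in $B(c,4r)\setminus B(c,2r)$ $(\delta,r)$-shadows Brownian motion in $B(c,7r)$.
\end{enumerate}
The \emph{children} of a square $S$ are the $4^k$ dyadic squares of side $2^{-k}\ell(S)$ inside it. We call $S$ \emph{good} if (G1) and (G2) hold with $(c,r)=(c(S),\ell(S))$, and in addition:
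\begin{enumerate}
\item[(G3)] all but at most four children of $S$ contain at most $(\lambda^{1+\ep}r^{10/3})^2$ points of $\cP^\lambda$.
\end{enumerate}

Let $Z\subset A\subset\D$ be continua such that each point of $A$ is within $D_h$-distance $5\varrho$ of $Z$. Let $\Cl$ be the set of cells which meet $Z$. Let $H$ be the hitting distribution of $\Cl$ for the walk from a given starting point, conditioned on hitting $\Cl$. We regard $H$ as a probability measure on the cell centres.

We assume that every cell meeting $\D$ lies within $D_h$-distance $\varrho$ of its centre. By (V1), this has probability tending to $1$.

For $E\subset B(c,r)$, let $\mathsf{Hit}(E)$ be the event that Brownian motion hits $A$ before leaving $B(c,6r)$, and first does so within distance $2^{-k}r$ of $E$.

\begin{lem}\label{lem-compare}
For each $k$ there is $\delta>0$ with the following property. Suppose that (G1) and (G2) hold and that $B(c,8r)\subset\D$. Suppose also that the walk starts outside $B(c,8r)$, and that $Z$ meets both $B(c,2r)$ and the complement of $B(c,8r)$. Then for every $E\subset B(c,r)$,
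\[
H(E)\le C\,H(B(c,5r))\Bigl(\frac1k+\sup_{2.5r\le|y-c|\le3r}\PP_y[\mathsf{Hit}(E)]\Bigr).
\]
\end{lem}

\begin{proof}
Let $q_y(E)$ be the probability that the walk from $y$ hits $\Cl$ before leaving $B(c,5r)$, and first does so in $E$. Split the walk into excursions, each running from an entrance into $B(c,3r)$ to the next exit from $B(c,5r)$. Let $\Sigma(y)$ be the expected number of excursions which start at $y$ no later than the hitting time of $\Cl$, divided by the probability of hitting $\Cl$. By (G1), $\Sigma$ is supported on $2.5r\le|y-c|\le3r$. By the strong Markov property,
\[
H(E)=\sum_y\Sigma(y)\,q_y(E),\qquad H(B(c,5r))\ge\sum_y\Sigma(y)\,q_y(\C).
\]
It therefore suffices to show that $q_y(\C)$ is bounded below by a positive constant, and that $q_y(E)\le\PP_y[\mathsf{Hit}(E)]+1/k$.

Use the coupling in (G2). Replace each step of the walk by a path inside the union of the two cells involved. By (G1), the resulting curve $\Gamma$ stays within $3\delta r$ of the Brownian motion $B$. Let $T$ be the first time that $B$ is within distance $4\delta r$ of $A$. Before time $T$ the walk has not hit $\Cl$, since the centre of a cell of $\Cl$ is within $\delta r$ of $Z$.

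Suppose that $T$ occurs before $B$ leaves $B(c,5.5r)$. Put $w=B_T$ and $t=2^{-k}r/10$. At each dyadic scale between $\delta r$ and $t$, the Brownian motion has a fixed positive probability of following a given self-crossing loop around $w$ to within a small fraction of that scale. These events are independent. So, with probability tending to $1$ as $\delta\to0$, every curve within $3\delta r$ of the path of $B$ from time $T$ until it leaves $B(w,t)$ contains a loop around $B(w,10\delta r)$.

Both $A$ and $Z$ are connected and have diameter at least $6r$. Both meet $B(w,10\delta r)$, by (G1). Hence $B$ hits $A$ and $\Gamma$ hits $Z$ during this time interval. When $\Gamma$ hits $Z$, the walk visits a cell of $\Cl$. So the first hitting points of $A$ by $B$ and of $\Cl$ by the walk are both within $3t$ of $w$.

For small $\delta$ this gives the upper bound on $q_y(E)$. It also shows that $q_y(\C)$ is at least the probability that $B$ hits $A$ before leaving $B(c,4r)$, minus $1/k$. That probability is bounded below, since $A$ crosses $B(c,8r)\setminus B(c,2r)$.
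\end{proof}

From now on $\delta$ is given by Lemma~\ref{lem-compare}. Call a child $S'$ of $S$ \emph{typical} if it contains at most $(\lambda^{1+\ep}\ell(S)^{10/3})^2$ points of $\cP^\lambda$ and
\begin{equation}\label{eqn-typical}
|a(S')-a(S)|\le k^{1/2+3\theta},\qquad2^{-k-k^{0.7}}\le\frac{H(S')}{H(S)}\le2^{-k+k^{0.7}} .
\end{equation}

\begin{lem}\label{lem-typical}
Suppose that $A$ is a local continuum of diameter at least $c_0$, and define tameness using $K=A$. Let $S$ be a good and tame square with centre $c$ and side $r$, for which the hypotheses of Lemma~\ref{lem-compare} hold. Suppose that
\begin{equation}\label{eqn-doubling}
H(B(c,5r))\le k^{\theta/2}H(S).
\end{equation}
Then the children of $S$ which are not typical have total $H$-mass at most $Ck^{-\theta/2}H(S)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-compare} and~\eqref{eqn-doubling}, a set $E\subset S$ has mass at most $Ck^{-\theta/2}H(S)$ provided that
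\begin{equation}\label{eqn-hit}
\PP_y[\mathsf{Hit}(E)]\le Ck^{-\theta}\qquad\text{whenever }2.5r\le|y-c|\le3r .
\end{equation}
If $\dist(y,A)<r/k$, then~\eqref{eqn-hit} holds for every $E\subset S$ by the Beurling estimate. So consider the remaining points $y$. The component $U_y$ of $B(c,6r)\setminus A$ containing $y$ is simply connected. Thus Lemma~\ref{lem-makarov} applies to it after scaling by $1/r$.

The children which violate the first condition in~\eqref{eqn-typical} satisfy~\eqref{eqn-hit}, by Lemma~\ref{lem-thick}.

There are at most $2^{k-k^{0.7}}+4$ children which contain too many Poisson points or have too large a mass. They satisfy~\eqref{eqn-hit}, by Lemma~\ref{lem-makarov}(ii).

Finally, choose a maximal $r/(2k)$-separated set of the points $y$ under consideration. It has at most $Ck^2$ elements. For each of them take the squares given by Lemma~\ref{lem-makarov}(i), together with all squares of the same size within distance $2^{-k}r$ of these. We get a family of at most $Ck^22^{k+k^{2/3}}$ squares. By Harnack's inequality, the children outside this family satisfy~\eqref{eqn-hit}. The children inside it whose mass is too small have total mass at most $Ck^22^{k^{2/3}-k^{0.7}}H(S)$.
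\end{proof}

Put
\[
J=\Bigl\lfloor\frac{3(1-\ep)}{10k}\log_2\lambda\Bigr\rfloor,\qquad n=Jk,\qquad r_j=2^{-jk}.
\]
Thus $\lambda r_j^{10/3}\ge\lambda^\ep$ for $j\le J$.

\begin{lem}\label{lem-good}
Fix $k$ and $\rho,\beta>0$. There is $j_0$ such that the following holds with probability tending to $1$ as $\lambda\to\infty$. For every $x$ with $\rho\le|x|\le1/2$, there are at most $\beta J$ indices $j\in[j_0,J]$ for which $|a(S_{jk}(x))|\le\ep n/10$ but $S_{jk}(x)$ is not good.
\end{lem}

\begin{proof}
Goodness at one scale depends on the field at all smaller scales. So we first replace it by an event which depends only on an annulus.

Let $z$ be the centre of $S_n(x)$. There are at most $4^{n+1}$ possibilities for $z$, and $S_{jk}(z)=S_{jk}(x)$ for $j\le J$. Choose $j_0$ so that $16r_{j_0}<\rho/100$. For $j\ge j_0$, put
\[
\widehat h=h(r_j\cdot+z)-h_{16r_j}(z),\qquad N_j=\lambda r_j^{10/3}e^{\gamma h_{16r_j}(z)} .
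\]
In the rescaled coordinates, the Poisson process has intensity $N_j\mu_{\widehat h}$, and $D_h=(N_j/\lambda)^{1/4}D_{\widehat h}$.

Fix a small $\eta>0$. Let $\mathbb A=\{\eta<|w|<10\}$ and $\mathbb A^+=\{\eta/2\le|w|\le11\}$. Let $G_j$ be the event that the following hold in the rescaled coordinates, with $N=N_j$.
\begin{enumerate}[(a)]
\item $D_{\widehat h}(w,\partial B(w,\eta/10))\ge N^{-1/8}$ for all $w\in\mathbb A^+$.
\item Each $w\in\mathbb A^+$ is within $D_{\widehat h}$-distance $N^{-1/8}/10$ of a Poisson point.
\item The walk from each Poisson point with $1\le|w|\le5$ $(\eta,1)$-shadows Brownian motion in $\{2\eta<|w|<9\}$.
\item There are at most $N^2$ Poisson points in $\mathbb A$.
\end{enumerate}
Under (a) and (b), the cell of a point $p\in\mathbb A$ and its adjacencies are determined by the configuration in $B(p,\eta/10)$. So $G_j$ is determined by the field and the Poisson points in $\{\eta/4<|w|<12\}$.

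\emph{The event $G_j$ implies goodness.} Suppose that $|a(S_{jk}(x))|\le\ep n/10$. By~\eqref{eqn-circle}, with probability tending to $1$, uniformly in $x$ and $j$,
\[
\lambda^{\ep/2}\le N_j\le\lambda^{1+\ep}r_j^{10/3}.
\]
Suppose also that $G_j$ occurs, and that $\eta$ is small in terms of $k$ and $\delta$.

The distances in (a) correspond to $D_h$-distances of at least $\lambda^{-1/4+\ep/16}>10\varrho$. So, in the rescaled coordinates, a set as in (G1) lies either in $B(w,\eta/10)$ for some $w\in\mathbb A^+$ or in $B(0,\eta)$. This gives (G1). Brownian motion from $|w|\ge1$ reaches $B(0,2\eta)$ before leaving $B(0,9)$ with probability at most $C/\log\eta^{-1}$. So (c) gives (G2). The closed disk of radius $\eta$ meets at most four children, so (d) gives (G3).

It is therefore enough to bound, for each $z$, the number of $j$ such that $N_j\ge\lambda^{\ep/2}$ and $G_j$ fails.

\emph{One scale.} Suppose for a moment that $\widehat h$ is a zero-boundary GFF on $B(0,16)$ and that $N$ is deterministic. Then (a)--(d) hold with probability tending to $1$ as $N\to\infty$. Indeed, this is true for a rescaled copy of the quantum cone in a disk away from the origin, by (V1), (V2), and the positivity of distances and finiteness of areas. The laws of the two fields on $B(0,14)$ are mutually absolutely continuous.

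Now let $\mathcal F_j$ be generated by $h$ and $\cP^\lambda$ outside $B(z,16r_j)$. Then $N_j$ is $\mathcal F_j$-measurable. Given $\mathcal F_j$, the field $\widehat h$ on $B(0,16)$ is a zero-boundary GFF plus a harmonic function vanishing at $0$. If the radius $16r_j$ is $M$-good at $z$, this function is bounded by $M$ on $B(0,15)$. By the Cameron--Martin formula, the conditional law of $\widehat h|_{B(0,14)}$ then has a density with respect to the zero-boundary law whose $L^2$ norm is at most $C(M)$.

Let $\chi_j$ be the indicator of the event that $16r_j$ is $M$-good, $N_j\ge\lambda^{\ep/2}$, and $G_j$ fails. By the Cauchy--Schwarz inequality,
\[
\E[\chi_j\mid\mathcal F_j]\le p(\lambda),\qquad\text{where }p(\lambda)\to0\text{ as }\lambda\to\infty .
\]

\emph{Many scales.} Choose $q$ with $16\cdot2^{-qk}<\eta/4$. Then $\chi_j$ is $\mathcal F_{j+q}$-measurable. Treating each residue class modulo $q$ separately, we get
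\[
\PP\Bigl[\sum_j\chi_j\ge\beta J/2\Bigr]\le q\,2^Jp(\lambda)^{\beta J/(2q)}\le5^{-n}
\]
for large $\lambda$.

On $\D$, the field $h$ is a whole-plane GFF minus $\gamma\log|\cdot|$, and the logarithm oscillates by at most $1$ on each $B(z,16r_j)$. So by (S) we can choose $M$ such that, outside probability $C5^{-n}$, at most $\beta J/2$ of the radii $16r_j$ fail to be $M$-good. A union bound over $z$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-walk}}

We now add up the single-scale estimates of Section~\ref{sec-walk}. The difficulty is that the walk is controlled only where there are many cells. This requires control of the field, which in turn requires control of the walk. We handle this with a stopping argument.

\begin{proof}[Proof of Theorem~\ref{thm-walk}]
\emph{Step 1: setup.} By scale invariance we may replace $R$ by a fixed radius $s$, and the intensity by $\lambda=(R/s)^4$. Then $R^{6/5}$ is a constant times $\lambda^{3/10}$. Choose $s$, then $c_0$, then $r_*<c_0/20$, so small that the following hold with probability at least $1-\ep$:
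\begin{itemize}
\item $\cB(0,2s)\subset B(0,1/4)$;
\item $B(0,c_0)\subset\cB(0,s/2)$;
\item the Euclidean distance between $\cB(0,3s/2)$ and $\C\setminus\cB(0,2s)$ is at least $10r_*$.
\end{itemize}
We work on this event, intersected with finitely many events whose probabilities tend to $1$ as $\lambda\to\infty$. None of them depends on the starting point of the walk. The integer $k$ will be large in terms of $\ep$ and $c_0$, and is fixed before $\lambda\to\infty$.

\emph{Step 2: the local set.} For the first choice of $\Cl_R$, take $Z=A=\overline{\cB(0,s)}$. This agrees with the local continuum $K_{0,s}$ from the proof of Theorem~\ref{thm-balls}.

For the second choice, intersect each cell with the closed $D_h$-ball of radius $\varrho$ about its centre. On our event this does not change any cell meeting $\D$. Let $Z_0=\{0\}$. Let $Z_{m+1}$ be the union of $Z_m$ and all the truncated cells which meet it. Let $A_m$ be the closed $5\varrho$-neighbourhood of $Z_m$ for $D_h$.

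Given $Z_m$, the set $Z_{m+1}$ is determined by $h$ and $\cP^\lambda$ on any open set containing $A_m$. By induction, for open $V$ the event $\{A_m\subset V\}$ is determined by $h|_V$ and $\cP^\lambda\cap V$. The conditional law of $\cP^\lambda\cap V$ given $h$ depends only on $h|_V$. So $A_m$ is a local continuum, once we replace it by $\overline{B(0,1/2)}$ whenever it leaves $B(0,1/2)$.

The graph ball $\Cl_R$ is the set of cells meeting $Z_m$, where $m$ is the largest integer with $Z_m\subset\overline{\cB(0,s)}$. Take $Z=Z_m$ and $A=A_m$ for this $m$. With probability tending to $1$ we have $m\le\lambda^2$. As $n\asymp\log\lambda$, we can take $b$ so large in Lemma~\ref{lem-chain} that its conclusion holds simultaneously for $A_1,\dots,A_{\lfloor\lambda^2\rfloor}$, for any fixed finite number of chain lengths which are at least $n$.

In both cases $Z$ contains $0$ and has diameter at least $c_0$, and $H$ is supported in $\cB(0,3s/2)$. So the geometric hypotheses of Lemma~\ref{lem-compare} hold for every square of positive $H$-mass and side at most $r_*$.

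\emph{Step 3: consequences of the energy bound.} Write $T_j(x)=S_{jk}(x)$. Apply Lemma~\ref{lem-chain} to the nested squares containing $x$. For all $x\in\D$ we get
\begin{equation}\label{eqn-spine}
\sum_{i=0}^n\En(S_i(x))\le Cn .
\end{equation}

Next, for each $j\le J$ choose a connected set which attains $\Mn(T_j(x))$. Together with the nested squares containing $x$, these sets form a connected set of at most $Ck^\theta n$ squares. The $j$th set only involves levels within $m_k$ of $jk$. So we can split the indices $j$ into at most $Ck^\theta$ residue classes, within each of which these ranges of levels are disjoint. Within one class, the Whitney squares form a sparse family, and so do the squares of maximal energy. Lemma~\ref{lem-chain} gives
\[
\sum_{j\le J}\Mn(T_j(x))\le Ck^{2\theta}n=Ck^{1+2\theta}J .
\]
Hence, for every $x$, at most $Ck^{-\theta}J$ of the squares $T_j(x)$ fail to be tame.

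\emph{Step 4: most steps are typical.} Let $x$ be sampled from $H$. Put $\beta=k^{-\theta/2}$ and $\rho=2^{-k}r_*$. By (V2) and the continuity of $D_h$, conditions (G1) and (G2) hold for $(c,r)=(0,r_*)$ with probability tending to $1$. Lemma~\ref{lem-compare} and the Beurling estimate then give $H(B(0,\rho))\le C/k$.

Take $j_0$ from Lemma~\ref{lem-good}. Call $j\in[j_0,J)$ \emph{bad} if $T_j(x)$ is not tame, or is not good, or violates~\eqref{eqn-doubling}, or if its child $T_{j+1}(x)$ is not typical. Let $j_*$ be the first $j\ge j_0$ with $|a(T_j(x))|>\ep n/10$, or $j_*=J$ if there is no such $j\le J$.

The balls $B(c(S),5\ell(S))$ of a given level have bounded overlap. So the squares of that level which violate~\eqref{eqn-doubling} have total mass at most $C\beta$. Combining this with Step 3 and Lemmas~\ref{lem-typical} and~\ref{lem-good}, we find that
\[
\int_{\{|x|\ge\rho\}}\#\{j<j_*:\ j\text{ is bad}\}\,dH(x)\le C\beta J .
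\]
Thus, outside a set of $H$-mass $C\sqrt\beta$, at most $\sqrt\beta J$ indices $j<j_*$ are bad. Fix such an $x$.

We bound $a(T_{j_*}(x))$ by using~\eqref{eqn-typical} at the indices which are not bad. At the bad ones, which account for at most $\sqrt\beta n$ levels, we use~\eqref{eqn-energy}, \eqref{eqn-spine} and the Cauchy--Schwarz inequality. This gives
\[
|a(T_{j_*}(x))|\le|a(T_{j_0}(x))|+Jk^{1/2+3\theta}+C(\sqrt\beta n)^{1/2}n^{1/2}
\le\bigl(o(1)+k^{-1/2+3\theta}+C\beta^{1/4}\bigr)n .
\]
For large $k$ the right side is less than $\ep n/10$. So $j_*=J$, and at most $\sqrt\beta J$ indices in $[j_0,J)$ are bad.

\emph{Step 5: the mass of the last square.} Let
\[
I_j=\log_2\frac{H(T_j(x))}{H(T_{j+1}(x))}\ge0 .
\]
A square has $4^k$ children, so $H\{I_j>2k+t\}\le2^{-t}$. Hence $\sum_j(I_j-3k)_+\le J$ outside a set of mass $C2^{-k}$. Also $H(T_{j_0}(x))\ge1/n$ outside a set of mass $o(1)$.

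When $j$ is not bad, $|I_j-k|\le k^{0.7}$. Summing over $j$, we get
\[
\bigl|\log_2H(T_J(x))+n\bigr|\le\bigl(o(1)+Ck^{-0.3}+C\sqrt\beta\bigr)n\le\ep n .
\]
Recalling the definition of $n$, we conclude that
\begin{equation}\label{eqn-last}
\lambda^{-3/10-\ep}\le H(T_J(x))\le\lambda^{-3/10+\ep}
\end{equation}
outside a set of mass $C\sqrt\beta+o(1)$.

\emph{Step 6: from squares to cells.} For $x$ as in Step 4, some $j\ge(1-2\sqrt\beta)J$ is not bad. For this $j$, and $k$ large, we have $\lambda r_j^{10/3}\le\lambda^{2\ep}$. The typical child $T_{j+1}(x)$ contains $T_J(x)$. So $T_J(x)$ contains at most $\lambda^{6\ep}$ points of $\cP^\lambda$.

In such a square, the points $x$ with $H(x)<\lambda^{-7\ep}H(T_J(x))$ carry at most a fraction $\lambda^{-\ep}$ of its mass. With~\eqref{eqn-last}, this gives
\[
\lambda^{-3/10-8\ep}\le H(x)\le\lambda^{-3/10+\ep}
\]
outside a set of $H$-mass at most $C\sqrt\beta+o(1)\le\ep$. This holds for all admissible starting points, with probability at least $1-\ep-o(1)$. Since $\ep$ was arbitrary, the theorem follows.
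\end{proof}

\section{Open questions}

\begin{enumerate}
\item Theorem~\ref{thm-balls} describes typical points for harmonic measure. It does not give the rest of the multifractal spectrum, nor the dimension of the outer boundary of an LQG ball. What are these for general $\gamma$? Unlike the exponent $1/(\xi Q)$, they should depend on the local set.

\item Does Theorem~\ref{thm-walk} hold for the uniform infinite planar triangulation? For a random planar map in the $\gamma$-LQG class, we expect harmonic measure on a ball with $N$ vertices to be carried by $N^{2/(4+\gamma^2)+o(1)}$ of them, an exponent which does not involve $d_\gamma$. Our argument needs no rate in the invariance principle. It does need the graph to be locally determined by the field and independent noise.

\item What is the dimension of harmonic measure on an LQG geodesic? As noted after Theorem~\ref{thm-balls}, for the Brownian plane it cannot be $6/5$.
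\end{enumerate}

\begin{thebibliography}{99}
\small
\bibitem{Anc} A.~Ancona. On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$. \emph{J. London Math. Soc.} 34 (1986).

\bibitem{Aru} J.~Aru. KPZ relation does not hold for the level lines and SLE$_\kappa$ flow lines of the Gaussian free field. \emph{Probab. Theory Related Fields} 163 (2015).

\bibitem{CLGplane} N.~Curien and J.-F.~Le Gall. The Brownian plane. \emph{J. Theoret. Probab.} 27 (2014).

\bibitem{CLGtree} N.~Curien and J.-F.~Le Gall. The harmonic measure of balls in random trees. \emph{Ann. Probab.} 45 (2017).

\bibitem{DDDF} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132 (2020).

\bibitem{DFGPS} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178 (2020).

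\bibitem{Dup} B.~Duplantier. Conformally invariant fractals and potential theory. \emph{Phys. Rev. Lett.} 84 (2000).

\bibitem{DMS} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).

\bibitem{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185 (2011).

\bibitem{Gwy} E.~Gwynne. The dimension of the boundary of a Liouville quantum gravity metric ball. \emph{Comm. Math. Phys.} 378 (2020).

\bibitem{GHMkpz} E.~Gwynne, N.~Holden and J.~Miller. An almost sure KPZ relation for SLE and Brownian motion. \emph{Ann. Probab.} 48 (2020).

\bibitem{GHM} E.~Gwynne, N.~Holden and J.~Miller. Dimension transformation formula for conformal maps into the complement of an SLE curve. arXiv:1603.05161.

\bibitem{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).

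\bibitem{GMSvor} E.~Gwynne, J.~Miller and S.~Sheffield. The Tutte embedding of the Poisson--Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. \emph{Comm. Math. Phys.} 374 (2020).

\bibitem{GMSun} E.~Gwynne, J.~Miller and X.~Sun. Almost sure multifractal spectrum of Schramm--Loewner evolution. \emph{Duke Math. J.} 167 (2018).

\bibitem{GP} E.~Gwynne and J.~Pfeffer. KPZ formulas for the Liouville quantum gravity metric. \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{GPS} E.~Gwynne, J.~Pfeffer and S.~Sheffield. Geodesics and metric ball boundaries in Liouville quantum gravity. \emph{Probab. Theory Related Fields} 182 (2022).

\bibitem{HS} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175 (2012).

\bibitem{Law} G.~F.~Lawler. A discrete analogue of a theorem of Makarov. \emph{Combin. Probab. Comput.} 2 (1993).

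\bibitem{Mak} N.~G.~Makarov. On the distortion of boundary sets under conformal mappings. \emph{Proc. London Math. Soc.} 51 (1985).

\bibitem{MQ} J.~Miller and W.~Qian. The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions. \emph{Probab. Theory Related Fields} 177 (2020).

\bibitem{MS} J.~Miller and S.~Sheffield. Liouville quantum gravity and the Brownian map II: geodesics and continuity of the embedding. \emph{Ann. Probab.} 49 (2021).

\bibitem{RV} R.~Rhodes and V.~Vargas. KPZ formula for log-infinitely divisible multifractal random measures. \emph{ESAIM Probab. Stat.} 15 (2011).

\bibitem{SS} O.~Schramm and S.~Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).
\end{thebibliography}

\end{document}
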